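\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\rho}{\varrho}

\title{Asymptotic Dimension of Hyperconvex Metric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a complete, $4$-hyperconvex metric space has finite asymptotic dimension as soon as it is finite-dimensional at a single scale. Consequently, every group acting properly and coboundedly on a hyperconvex metric space has finite asymptotic dimension. This applies to all Helly groups, and hence to Garside groups and to Artin groups of spherical type or type FC.

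Furthermore, we bound the asymptotic dimension of an integer-valued metric space in terms of its combinatorial dimension.
\end{abstract}

\maketitle


\section{Introduction}\label{Sec:Intro}

Hyperconvex metric spaces were introduced by Aronszajn and Panitchpakdi \cite{AroP} in order to study extensions of mappings. Since the work of Lang \cite{Lan}, they also serve as models of non-positive curvature in geometric group theory. Hyperbolic groups, cubical groups, mapping class groups and many Artin groups all act properly and coboundedly on such spaces, see \cite{ChaCGHO,HaeHP,HuaO} and the survey \cite{Hae}. This raises the question of how much large-scale geometry is forced by the intersection pattern of balls alone. In this paper we show that it forces finite asymptotic dimension, under a condition that is obviously necessary.

We write $B(x,r)$ for the closed ball of radius $r\geq 0$ around $x$. Call a family of balls $B(x_i,r_i)$ in a metric space $(X,d)$ \emph{compatible} if $d(x_i,x_j)\leq r_i+r_j$ for all $i,j$. The space $X$ is \ldots
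\begin{itemize}
\item \emph{hyperconvex} if every compatible family has a common point;
\item \emph{$n$-hyperconvex} if this holds for families of $n$ balls, and \emph{finitely hyperconvex} if it holds for all finite families;
\item \emph{coarsely hyperconvex} if there is some $c\geq0$ such that $\bigcap_i B(x_i,r_i+c)\neq\emptyset$ for every compatible family.
\end{itemize}
Miesch and Pav\'on proved that every complete, $4$-hyperconvex metric space is finitely hyperconvex \cite[Theorem~1.2]{MieP}.

An \emph{$r$-chain} is a finite sequence of points in which consecutive points are at distance at most $r$. A coloring of $X$ is an \emph{$(r,D)$-coloring} if every monochromatic $r$-chain has diameter at most $D$. The \emph{asymptotic dimension} $\asdim X$, due to Gromov \cite{Gro}, is the least $n$ such that for every $r>0$ there is an $(r,D)$-coloring with $n+1$ colors for some $D<\infty$, compare \cite{BelD}. We say that $X$ is \emph{finite-dimensional at some scale} if it has an $(r,D)$-coloring with finitely many colors for one pair of positive numbers $r,D$.

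\begin{Thm}\label{Thm:Main}
Let $X$ be a complete, $4$-hyperconvex metric space. Then the following are equivalent:
\begin{enumerate}[(i)]
\item $X$ is finite-dimensional at some scale.
\item $X$ has finite asymptotic dimension.
\end{enumerate}
More precisely, if $N$ colors suffice in (i), then $\asdim X<6^N N$, and there is some $A=A(N)$ such that $X$ has an $(r,r^A)$-coloring with $6^NN$ colors for all sufficiently large $r$.
\end{Thm}

Note that $4$-hyperconvexity cannot be weakened to $2$-hyperconvexity. Every connected metric graph with unit edges is $2$-hyperconvex and satisfies (i), but its asymptotic dimension may be infinite.

Condition (i) holds for all spaces of \emph{bounded geometry}. By this we mean that some subset $\Gamma$ is within bounded distance of every point and satisfies $\sup_{x\in\Gamma}|\Gamma\cap B(x,R)|<\infty$ for all $R$. An isometric action of a group $G$ is \emph{proper} if the sets $\{g\in G: d(x,gx)\leq R\}$ are finite, and \emph{cobounded} if some orbit is within bounded distance of every point.

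\begin{Thm}\label{Thm:Groups}
Every coarsely hyperconvex metric space of bounded geometry has finite asymptotic dimension. In particular, this holds for every finitely generated group which acts properly and coboundedly by isometries on a coarsely hyperconvex metric space.
\end{Thm}

A connected graph is \emph{Helly} if every family of pairwise intersecting combinatorial balls has a common vertex. A \emph{Helly group} is a group acting properly and cocompactly on such a graph.

\begin{Cor}\label{Cor:Helly}
Every Helly group has finite asymptotic dimension. This includes
\begin{enumerate}[(i)]
\item all weak Garside groups of finite type,
\item all Artin groups of spherical type or, more generally, of type FC, and
\item all finitely presented graphical $C(4)$--$T(4)$ small cancellation groups.
\end{enumerate}
\end{Cor}

Finite asymptotic dimension implies for instance the coarse Baum--Connes conjecture \cite{Yu}. It has been established for several families, each time by a method adapted to the family. These are hyperbolic groups \cite{Gro}, braid groups and some related Artin groups \cite{BelF}, buildings \cite{DymS}, finite-dimensional CAT(0) cube complexes \cite{Wri}, mapping class groups \cite{BesBF} and hierarchically hyperbolic groups \cite{BehHS}. The last class is coarsely hyperconvex by \cite{HaeHP}, so Theorem~\ref{Thm:Groups} contains the finiteness statements of \cite{BesBF,BehHS}. To the best of our knowledge, Corollary~\ref{Cor:Helly} is new already for Garside groups, and even for the Artin groups of types $E_6$, $E_7$ and $E_8$. The analogous problem for CAT(0) groups is not addressed here; see \cite{PapS} for a recent result on three-dimensional CAT(0) manifolds.

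Our third main result needs neither a group action nor local finiteness. Let $\E(F)$ denote the injective hull of a metric space $F$ \cite{Isb}. The \emph{combinatorial dimension} of $X$, introduced by Dress \cite{Dre}, is the supremum of the dimensions of the polyhedral complexes $\E(F)$ over all finite subsets $F\subset X$.

\begin{Thm}\label{Thm:Combinatorial}
Let $X$ be a metric space with an integer-valued metric and with combinatorial dimension at most $n$. Then $\asdim X<6^{n+1}(n+1)$.
\end{Thm}

This covers all Helly graphs of finite combinatorial dimension. We do not expect the bounds in Theorems~\ref{Thm:Main} and \ref{Thm:Combinatorial} to be optimal.

The proof has two parts. First, we color a finite set of diameter $\Delta$. To each of its points we attach a slowly shrinking family of balls, and we sort the points by the time at which these families start to distinguish nearby points. This costs six colors, and it is then repeated within each piece. If the procedure could go on for $N$ rounds, hyperconvexity would produce a large $N$-dimensional cube, which (i) excludes. On the final pieces, chains are so inefficient that the given coloring can be pulled back to the scale $r$. The monochromatic chains have diameter at most $Cr^{N+1}\log_2(2\Delta)$. In the second part, we remove the dependence on $\Delta$ by a descending induction on the scale, which needs no further colors.

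The idea of first excluding long monochromatic geodesics and then contracting appears in Wright's work on cube complexes \cite{Wri}. His argument relies on hyperplanes, which are not available here.


\section{Colorings}\label{Sec:Colorings}

In this section we collect four elementary tools. A set is \emph{$r$-connected} if any two of its points are joined by an $r$-chain within the set. The maximal $r$-connected subsets are its \emph{$r$-components}.

\begin{Lem}\label{Lem:Compactness}
If every finite subset of $X$ has an $(r,D)$-coloring with $K$ colors, then so has $X$.
\end{Lem}

\begin{proof}
For each finite $F\subset X$, the elements of $\{1,\ldots,K\}^X$ which restrict to an $(r,D)$-coloring of $F$ form a closed set. These sets have the finite intersection property, so they have a common element by Tychonoff's theorem.
\end{proof}

The next lemma is a quantitative form of the finite union theorem, see \cite{BelD}.

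\begin{Lem}\label{Lem:Union}
Let $U,V$ be disjoint subsets of a metric space. Suppose that $U$ has an $(r,D)$-coloring and $V$ has a $(D+2r,D')$-coloring with the same set of colors. Then together they form an $(r,D'+2D+2r)$-coloring of $U\cup V$.
\end{Lem}

\begin{proof}
Consider a monochromatic $r$-chain. Each run of consecutive points in $U$ has diameter at most $D$, so we may assume that the chain meets $V$. Its points in $V$ then form a monochromatic $(D+2r)$-chain, and every other point is within distance $D+r$ of one of them.
\end{proof}

We will have to choose a number from an interval which varies from point to point, in such a way that the choice is locally constant on each color class. The endpoints of the interval need not vary in a Lipschitz manner. The following dyadic argument is related to the interior point problem in differential privacy, compare \cite{BunNSV}.

\begin{Lem}\label{Lem:Selection}
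Let $Y$ be the vertex set of a graph and let $h\geq1$ be an integer. Suppose that $t\colon Y\times\{0,\ldots,2h\}\to\{0,\ldots,2^h-1\}$ satisfies
\[
t(x,s+1)\leq t(y,s)
\]
whenever $s<2h$ and $x,y$ are equal or adjacent. Then there are a function $\tau\colon Y\to\Z$ with $t(x,2h)\leq\tau(x)\leq t(x,0)$ and a coloring of $Y$ with six colors such that adjacent vertices of the same color have the same value of $\tau$.
\end{Lem}

\begin{proof}
For $0\leq j\leq h$, define the interval
\[
W(x,j):=[t(x,h+j),t(x,h-j)].
\]
If $x,y$ are equal or adjacent and $j<h$, then $W(y,j)\subset W(x,j+1)$. Let $j(x)$ be the least $j$ such that $W(x,j)$ contains a multiple of $2^{h-j}$. It exists since $j=h$ qualifies, and we have $|j(x)-j(y)|\leq1$ for adjacent vertices.

The interval $W(x,j(x))$ contains $t(x,h)$ and a multiple of $2^{h-j(x)}$. Hence it contains one of the numbers obtained by rounding $t(x,h)$ up or down to such a multiple. Let $\tau(x)$ be this number, and give $x$ the color
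\[
\bigl(j(x)\bmod 2,\ \tau(x)/2^{h-j(x)}\bmod 3\bigr).
\]

Let $x,y$ be adjacent and of the same color. Then $j(x)=j(y)=:j$. It is enough to show that $\tau(x)$ and $\tau(y)$ are among three consecutive multiples of $2^{h-j}$. For $j\leq1$, this holds because both lie in $[0,2^h)$. For $j\geq2$, the interval $W(x,j-1)$ contains $t(x,h)$ and $t(y,h)$, but no multiple of $2^{h-j+1}$. Thus these two numbers lie between the same two consecutive multiples of $2^{h-j+1}$, and the corresponding closed interval also contains $\tau(x)$ and $\tau(y)$.
\end{proof}

Hyperconvexity will only be used through the following standard observation.

\begin{Lem}\label{Lem:Extension}
Let $X$ be finitely hyperconvex, let $a_1,\ldots,a_p\in X$ and let $(Q,\delta)$ be a finite metric space. Let $r_1,\ldots,r_p\colon Q\to\R$ be $1$-Lipschitz functions with
\[
d(a_i,a_j)\leq r_i(q)+r_j(q)
\]
for all $i,j$ and all $q\in Q$. Then there is a $1$-Lipschitz map $g\colon Q\to X$ such that $d(g(q),a_i)\leq r_i(q)$ for all $i$ and $q$.
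\end{Lem}

\begin{proof}
The case $i=j$ shows that $r_i\geq0$. We define $g$ one point at a time. Assume that it is defined on $Q'\subset Q$ and let $q\notin Q'$. For $q'\in Q'$, we have
\[
d(g(q'),a_i)\leq r_i(q')\leq\delta(q,q')+r_i(q).
\]
Hence the balls $B(a_i,r_i(q))$ together with the balls $B(g(q'),\delta(q,q'))$, $q'\in Q'$, form a compatible family. Let $g(q)$ be a common point.
\end{proof}


\section{Shrinking balls}\label{Sec:Shrinking}

The goal of this section is Proposition~\ref{Prop:Dichotomy}, which describes one round of our coloring procedure. It holds in every finite metric space.

Fix a finite metric space $(F,d)$, an integer $\Delta\geq1$ with $\diam F\leq\Delta$, and a number $T>0$. Put
\[
\lambda:=\frac1{2\Delta}\quad\text{and}\quad M:=2\Delta^2,
\]
and let $h$ be the least integer with $2^h>M$. Note that $h\leq2\log_2(2\Delta)$.

We write $\|\cdot\|$ for the maximum norm on $\R^F$ and $d_x:=d(x,\cdot)$. A function $f\in\R^F$ is \emph{thick} if
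\begin{equation}\label{Eq:Thick}
f(b)+f(b')\geq d(b,b')+2T\quad\text{for all }b,b'\in F.
\end{equation}
In other words, the balls $B(b,f(b))$ remain compatible when all radii are decreased by $T$. Define
\[
f^*(b):=\max_{b'\in F}\bigl(d(b,b')-f(b')\bigr)\quad\text{and}\quad
\Theta f:=(1-\lambda)f+\lambda(f^*+2T).
\]
This is a damped and shifted version of the map $f\mapsto\frac12(f+f^*)$, which is used in \cite{Dre,Lan} to retract onto the injective hull. For $x\in F$, we iterate $\Theta$ under the constraint that all balls contain $x$:
\[
f^x_0:=\Delta+T,\qquad f^x_{t+1}:=\max\{d_x,\Theta f^x_t\}.
\]

\begin{Lem}\label{Lem:Flow}
For all $x,y,b\in F$ and all integers $t\geq0$, the following hold:
\begin{enumerate}[(i)]
\item $f^x_t$ is thick and $f^x_t\geq d_x$,
\item $f^x_t-1\leq f^x_{t+1}\leq f^x_t$,
\item $\|f^x_t-f^y_t\|\leq d(x,y)$,
\item if $f^x_{t+1}(b)-f^y_{t+1}(b)>\|f^x_t-f^y_t\|$, then $f^x_{t+1}(b)=d(x,b)$, and
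\item $d(x,y)\leq 2T+1+\|f^x_M-f^y_M\|$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $f$ be thick, that is $f\geq f^*+2T$. Then $\Theta f\leq f$. Moreover, $\Theta f(b)+\Theta f(b')$ equals
\[
(1-2\lambda)\bigl(f(b)+f(b')\bigr)+\lambda\bigl(f(b)+f^*(b')+2T\bigr)+\lambda\bigl(f(b')+f^*(b)+2T\bigr).
\]
Each of the three brackets is at least $d(b,b')+2T$, and $\lambda\leq\frac12$. Hence $\Theta f$ is thick. By induction we get (i) and the second inequality in (ii). Since $f^*\geq-f$, the function $f=f^x_t\leq\Delta+T$ satisfies
\[
f-\Theta f=\lambda(f-f^*-2T)\leq2\lambda(f-T)\leq1,
\]
which completes (ii).

The map $f\mapsto f^*$ is $1$-Lipschitz, and therefore so is $\Theta$. This gives (iii) by induction. It also gives
\[
\Theta f^x_t(b)\leq\Theta f^y_t(b)+\|f^x_t-f^y_t\|\leq f^y_{t+1}(b)+\|f^x_t-f^y_t\|.
\]
Under the assumption of (iv) we thus have $f^x_{t+1}(b)>\Theta f^x_t(b)$, and so $f^x_{t+1}(b)=d(x,b)$.

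Finally, $f^x_t\geq d_x$ implies $(f^x_t)^*(x)\leq0$, whence $f^x_{t+1}(x)\leq(1-\lambda)f^x_t(x)+2\lambda T$. It follows that
\[
f^x_M(x)\leq2T+(1-\lambda)^M\Delta\leq 2T+e^{-\Delta}\Delta\leq2T+1.
\]
Together with $d(x,y)\leq f^y_M(x)$, this proves (v).
\end{proof}

Now fix $r\geq1$. For an $r$-connected set $Y\subset F$ and $x,y\in Y$, let $\delta_Y(x,y)$ be the least number of steps of an $r$-chain in $Y$ from $x$ to $y$. This is a metric on $Y$ with $d\leq r\delta_Y$. If $Z\subset Y$ is $r$-connected as well, then $\delta_Y\leq\delta_Z$ on $Z$.

\begin{Prop}\label{Prop:Dichotomy}
Let $m\geq2h$ be an integer and let $0<\rho\leq m$. Every $r$-connected set $Y\subset F$ has a coloring with six colors such that each $r$-component $Z$ of a color class satisfies at least one of the following:
\begin{enumerate}[(A)]
\item For all $x,y\in Z$, we have $d(x,y)\leq2T+1+m+\delta_Z(x,y)$.
\item For every $x\in Z$, there are $b\in F$ and $y,z\in Y$ with $\delta_Y(x,y),\delta_Y(x,z)\leq2m$ such that
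\begin{align}
f^y_M(b)&=d(y,b),\label{Eq:Active}\\
d(z,b)&\leq d(y,b)-\rho,\label{Eq:Inner}\\
d(v,b)&\leq d(y,b)+4rm+\tfrac{\rho}{m}\,\delta_Z(x,v)\quad\text{for all }v\in Z.\label{Eq:Support}
\end{align}
\end{enumerate}
\end{Prop}

Roughly speaking, (B) says that the distance from $b$ varies on $Y$ near $x$, but that it can hardly increase along $Z$.

\begin{proof}
For $x\in Y$ and an integer $s\geq0$, let $t(x,s)$ be the largest $t\in\{0,\ldots,M\}$ such that
\[
\|f^y_u-f^z_u\|\leq\rho\quad\text{for all }u\leq t\text{ and all }y,z\in Y\text{ with }\delta_Y(x,y),\delta_Y(x,z)\leq s.
\]
This is well defined since $f^y_0$ does not depend on $y$. If $\delta_Y(x,x')\leq1$, then $t(x,s+1)\leq t(x',s)$. Hence Lemma~\ref{Lem:Selection} applies to the function $(x,s)\mapsto t(x,m+s)$, where points at distance at most $r$ are adjacent. As $m+2h\leq2m$, we obtain a coloring with six colors and a function $\tau$ with
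\[
t(x,2m)\leq\tau(x)\leq t(x,m),
\]
which is constant on every $r$-component $Z$ of a color class.

Fix such a component and write $\tau$ for this constant. A shortest $r$-chain in $Z$ from $x$ to $v$ splits into $\lceil\delta_Z(x,v)/m\rceil$ subchains of at most $m$ steps. Since $\tau\leq t(w,m)$ for all $w\in Z$, we get
\begin{equation}\label{Eq:Slope}
\|f^x_\tau-f^v_\tau\|\leq\rho+\tfrac{\rho}{m}\,\delta_Z(x,v)\quad\text{for all }x,v\in Z.
\end{equation}
We distinguish two cases.

\medskip\noindent\textbf{\textit{Case 1.}} If $\tau=M$, then (A) follows from \eqref{Eq:Slope}, Lemma~\ref{Lem:Flow}(v) and $\rho\leq m$.

\medskip\noindent\textbf{\textit{Case 2.}} Assume that $\tau<M$. Let $x\in Z$ and $t:=t(x,2m)\leq\tau$. By maximality of $t$, there are $y,z\in Y$ with $\delta_Y(x,y),\delta_Y(x,z)\leq2m$ and $b\in F$ such that
\[
f^y_{t+1}(b)-f^z_{t+1}(b)>\rho\geq\|f^y_t-f^z_t\|.
\]
By Lemma~\ref{Lem:Flow}(iv), we have $f^y_{t+1}(b)=d(y,b)$. This gives \eqref{Eq:Active}, because $d_y\leq f^y_M\leq f^y_{t+1}$, and it gives \eqref{Eq:Inner}, because $d_z\leq f^z_{t+1}$. Furthermore, Lemma~\ref{Lem:Flow}(ii) yields $f^y_\tau(b)\leq f^y_t(b)\leq d(y,b)+1$, and so
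\[
f^x_\tau(b)\leq d(y,b)+1+2rm
\]
by Lemma~\ref{Lem:Flow}(iii). For $v\in Z$, we now combine this with $d(v,b)\leq f^v_\tau(b)$ and \eqref{Eq:Slope}. As $1+2rm+\rho\leq4rm$, we arrive at \eqref{Eq:Support}.
\end{proof}


\section{Bounded subsets}\label{Sec:Bounded}

In this section we iterate Proposition~\ref{Prop:Dichotomy} inside a finitely hyperconvex space. To see that the iteration stops, we use the Hex theorem \cite{Gal}: \emph{if $\{0,\ldots,a\}^N\subset l_\infty^N$ is colored with $N$ colors, then some monochromatic $1$-chain joins two opposite faces.}

\begin{Prop}\label{Prop:Bounded}
For all integers $N,D\geq1$, there is a constant $C=C(N,D)\geq1$ with the following property. Let $X$ be a finitely hyperconvex metric space which has a $(1,D)$-coloring with $N$ colors, and let $r,\Delta\geq1$. Then every finite set $F\subset X$ with $\diam F\leq\Delta$ has an
\[
\bigl(r,\,Cr^{N+1}\log_2(2\Delta)\bigr)\text{-coloring}
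\]
with $6^NN$ colors.
\end{Prop}

\begin{proof}
Rounding up only affects $C$, so we may assume that $r$ and $\Delta$ are integers. Let $M$ and $h$ be as in Section~\ref{Sec:Shrinking}. Put $a:=D+1$ and, for $j=1,\ldots,N$,
\[
m_j:=ha\,(100^Nr)^j,\qquad\rho_j:=100^{j-N}m_j.
\]
Then $m_j\geq2h$, $\rho_j\leq m_j$ and $m_1+\cdots+m_j\leq2m_j$. Moreover, we have
\begin{equation}\label{Eq:Scales}
a\leq\frac{\rho_1}{100}\qquad\text{and}\qquad
\max\Bigl\{\rho_i,\ rm_i,\ \frac{\rho_i}{m_i}m_j\Bigr\}\leq\frac{\rho_j}{100}\quad\text{for }i<j.
\end{equation}
We use the functions $f^x_t$ on $F$ for the parameter
\[
T:=3R,\quad\text{where }R:=4rm_N.
\]

We define \emph{pieces} of levels $0,\ldots,N$, some of which are called \emph{terminal}. The pieces of level $0$ are the $r$-components of $F$, and none of them is terminal. If $1\leq j\leq N$ and $Y$ is a non-terminal piece of level $j-1$, we color it according to Proposition~\ref{Prop:Dichotomy} with $m=m_j$ and $\rho=\rho_j$. The $r$-components of the color classes are pieces of level $j$, and such a piece is terminal if it satisfies (A). The rest of the proof consists of three steps.

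\medskip\noindent\textbf{Step I.} \emph{If some piece of level $N$ is not terminal, then there are points $b_j,y_j\in F$, $j=1,\ldots,N$, such that the numbers $c_j:=d(b_j,y_j)$ satisfy}
\begin{align}
d(b_i,y_j)&\leq c_i+\tfrac1{10}\rho_j&&\text{for }i<j,\label{Eq:Later}\\
d(b_j,y_i)&\leq c_j-\tfrac12\rho_j&&\text{for }i<j,\label{Eq:Earlier}\\
d(y_i,y_j)&\leq2R&&\text{for all }i,j,\label{Eq:Near}\\
d(b_i,b_j)&\leq c_i+c_j-4R&&\text{for all }i,j.\label{Eq:Overlap}
\end{align}

Let $Y_N$ be such a piece and let $Y_0\supset Y_1\supset\cdots\supset Y_N$ be the pieces of levels $0,\ldots,N$ which contain it. Then (B) holds for each pair $(Y,Z)=(Y_{j-1},Y_j)$. Pick any $x_N\in Y_N$. Given $x_j\in Y_j$ with $j\geq1$, let $b_j,y_j,z_j$ be the points provided by (B) for $x=x_j$, and continue with $x_{j-1}:=z_j\in Y_{j-1}$. By construction, both $y_j$ and $x_{j-1}$ are joined to $x_j$ by an $r$-chain in $Y_{j-1}$ with at most $2m_j$ steps. In particular,
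\begin{equation}\label{Eq:Base}
d(y_i,x_l)\leq2r(m_i+\cdots+m_l)\leq4rm_l\quad\text{for }i\leq l.
\end{equation}
For $l=N$, this shows that $d(y_i,x_N)\leq R$, and \eqref{Eq:Near} follows.

Let $i<j$. Then $y_j\in Y_{j-1}\subset Y_i$ and
\[
\delta_{Y_i}(x_i,y_j)\leq2(m_{i+1}+\cdots+m_j)+2m_j\leq6m_j.
\]
Hence \eqref{Eq:Support} and \eqref{Eq:Scales} give
\[
d(b_i,y_j)\leq c_i+4rm_i+6\,\frac{\rho_i}{m_i}m_j\leq c_i+\tfrac1{10}\rho_j.
\]
On the other hand, \eqref{Eq:Inner}, \eqref{Eq:Base} and \eqref{Eq:Scales} give
\[
d(b_j,y_i)\leq d(b_j,x_{j-1})+d(x_{j-1},y_i)\leq c_j-\rho_j+4rm_{j-1}\leq c_j-\tfrac12\rho_j.
\]

Finally, let $f:=f^{x_N}_M$. By \eqref{Eq:Active} and Lemma~\ref{Lem:Flow}(iii), we have $f(b_j)\leq c_j+R$ for every $j$. Since $f$ is thick, we conclude that $d(b_i,b_j)\leq c_i+c_j+2R-2T$, which is \eqref{Eq:Overlap}.

\medskip\noindent\textbf{Step II.} \emph{Every piece of level $N$ is terminal.}

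\medskip
Assume otherwise and take the points from Step~I. Let $Q:=\{0,\ldots,a\}^N\subset l^N_\infty$ and $\beta_j:=R+\frac12\rho_j$. For $q\in Q$, consider the $2N$ balls
\[
B(y_j,\,\beta_j-q_j)\quad\text{and}\quad B(b_j,\,c_j-\beta_j+q_j),\qquad j=1,\ldots,N.
\]
Their radii are $1$-Lipschitz functions of $q$. We check the hypothesis of Lemma~\ref{Lem:Extension} by estimating the sum of the radii for each pair of centers, using \eqref{Eq:Scales}.
\begin{itemize}
\item For $b_j,y_j$, the sum is exactly $c_j$.
\item For $y_i,y_j$, including $i=j$, it is at least $2R+\rho_1-2a\geq2R$. This suffices by \eqref{Eq:Near}.
\item For $b_i,b_j$, including $i=j$, it is at least $c_i+c_j-2R-\rho_N\geq c_i+c_j-4R$. This suffices by \eqref{Eq:Overlap}.
\item For $b_i,y_j$ with $i<j$, it is at least $c_i+\frac12\rho_j-\frac12\rho_i-a\geq c_i+\frac1{10}\rho_j$. This suffices by \eqref{Eq:Later}.
\item For $b_j,y_i$ with $i<j$, it is at least $c_j-\frac12\rho_j+\frac12\rho_i-a\geq c_j-\frac12\rho_j$. This suffices by \eqref{Eq:Earlier}.
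\end{itemize}
Hence there is a $1$-Lipschitz map $g\colon Q\to X$ such that $g(q)$ lies in all of these balls. As the radii at $b_j$ and $y_j$ add up to $d(b_j,y_j)$, we must have
\[
d(g(q),y_j)=\beta_j-q_j\quad\text{for all }j.
\]
Therefore $g$ is an isometric embedding. Pull back the given coloring of $X$ to $Q$. The Hex theorem then yields a monochromatic $1$-chain in $X$ of diameter at least $a>D$, a contradiction.

\medskip\noindent\textbf{Step III.} \emph{The coloring of $F$.}

\medskip
By Step~II, the terminal pieces form a partition of $F$. Let $Z$ be one of them. Since $2T+1+m_N\leq7R$, property (A) gives
\[
d(x,y)\leq7R+\delta_Z(x,y)\quad\text{for all }x,y\in Z.
\]
We apply Lemma~\ref{Lem:Extension} to the metric space $(Z,\delta_Z)$, with the centers $y\in Z$ and the radius functions $x\mapsto7R+\delta_Z(x,y)$. This gives a map $g_Z\colon Z\to X$ with
\begin{equation}\label{Eq:Contraction}
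d(g_Z(x),x)\leq7R\quad\text{and}\quad d(g_Z(x),g_Z(y))\leq\delta_Z(x,y).
\end{equation}

If $Z$ has level $j$, then each $x\in Z$ has received one of six colors at each of the levels $1,\ldots,j$. We fill up this list with a fixed color to length $N$ and append the color of $g_Z(x)$ in $X$. This defines a coloring of $F$ with $6^NN$ colors.

Consider a monochromatic $r$-chain. It lies in one piece of level $0$. Whenever it lies in a non-terminal piece, it lies in one piece of the next level. So it lies in one terminal piece $Z$. By \eqref{Eq:Contraction}, its image under $g_Z$ is a monochromatic $1$-chain in $X$, and hence its own diameter is at most
\[
D+14R\leq15R\leq120\,(D+1)\,100^{N^2}r^{N+1}\log_2(2\Delta).
\]
This completes the proof.
\end{proof}


\section{Local to global}\label{Sec:Global}

We now remove the factor $\log_2(2\Delta)$ and prove Theorem~\ref{Thm:Main}. Applying Proposition~\ref{Prop:Bounded} again and again would multiply the number of colors each time. Instead, we merge the old colors one after another by means of Lemma~\ref{Lem:Union}. A similar merging of colors is used by Buyalo and Lebedeva for self-similar spaces \cite{BuyL}.

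Throughout this section, $N,D\geq1$ are integers, $C=C(N,D)$ is the constant from Proposition~\ref{Prop:Bounded}, and
\[
K:=6^NN,\qquad P:=(N+2)^K,\qquad C':=3^{N+1}C+4.
\]

\begin{Lem}\label{Lem:Refine}
Let $X$ be a finitely hyperconvex metric space which has a $(1,D)$-coloring with $N$ colors. Let $r,\Delta\geq1$, $u:=C'\log_2(2\Delta)$ and $L\geq(ur)^P$. If a finite set $F\subset X$ has an $(L,\Delta)$-coloring with $K$ colors, then it has an $(r,(ur)^P)$-coloring with $K$ colors.
\end{Lem}

\begin{proof}
Let $F_1,\ldots,F_K$ be the given color classes and let $1\leq s\leq L$. Each $L$-component of $F_k$ has diameter at most $\Delta$, and each $s$-chain in $F_k$ lies in one such component. Applying Proposition~\ref{Prop:Bounded} to these components separately, we see that
\begin{equation}\label{Eq:Class}
F_k\text{ has an }\bigl(s,Cs^{N+1}\log_2(2\Delta)\bigr)\text{-coloring with $K$ colors.}
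\end{equation}

Put $E_k:=(ur)^{(N+2)^k}$. We show by induction that $F_1\cup\cdots\cup F_k$ has an $(r,E_k)$-coloring with $K$ colors. This is trivial for $k=0$. Assume that it holds for some $k<K$. Since
\[
E_k+2r\leq3E_k\leq E_K\leq L,
\]
we may use \eqref{Eq:Class} for $F_{k+1}$ with $s=3E_k$. By Lemma~\ref{Lem:Union}, we obtain a coloring of $F_1\cup\cdots\cup F_{k+1}$ with $K$ colors whose monochromatic $r$-chains have diameter at most
\[
C(3E_k)^{N+1}\log_2(2\Delta)+2E_k+2r\leq uE_k^{N+1}\leq E_k^{N+2}=E_{k+1}.
\]
The case $k=K$ is the claim.
\end{proof}

\begin{Prop}\label{Prop:Global}
There is some $r_0=r_0(N,D)$ with the following property. If $X$ is a finitely hyperconvex metric space which has a $(1,D)$-coloring with $N$ colors, then $X$ has an $(r,r^{2P})$-coloring with $K$ colors for every $r\geq r_0$.
\end{Prop}

\begin{proof}
Choose $r_0\geq2$ such that $C'\log_2\bigl(2r^{4P^2}\bigr)\leq r$ for all $r\geq r_0$. By Lemma~\ref{Lem:Compactness}, it is enough to color a finite set $F\subset X$. Consider the following property:
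\[
\mathsf{P}(r)\colon\quad F\text{ has an }(r,r^{2P})\text{-coloring with $K$ colors.}
\]
We claim that $\mathsf{P}(r^{2P})\Rightarrow\mathsf{P}(r)$ for $r\geq r_0$. Indeed, $\mathsf{P}(r^{2P})$ provides an $(L,\Delta)$-coloring with $L=r^{2P}$ and $\Delta=r^{4P^2}$. The number $u$ in Lemma~\ref{Lem:Refine} is then at most $r$, so $(ur)^P\leq r^{2P}=L$, and the lemma gives $\mathsf{P}(r)$.

Now $\mathsf{P}(s)$ trivially holds for all $s\geq\max\{1,\diam F\}$. Starting from any $r\geq r_0$, we reach this range after finitely many applications of $s\mapsto s^{2P}$. Hence $\mathsf{P}(r)$ holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
It is clear that (ii) implies (i). Conversely, assume that (i) holds with $N$ colors. After rescaling the metric, $X$ has a $(1,D)$-coloring with $N$ colors for some integer $D\geq 1$. By \cite[Theorem~1.2(i)]{MieP}, $X$ is finitely hyperconvex, and so Proposition~\ref{Prop:Global} shows that $\asdim X\leq K-1$. Rescaling changes the bound $r^{2P}$ only by a constant factor, so the last statement holds with $A:=2P+1$.
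\end{proof}


\section{Injective hulls}\label{Sec:Hulls}

It remains to deduce the other results of the introduction. Recall that the injective hull of a metric space $X$ is the set
\[
\E(X)=\Bigl\{f\in\R^X: f(x)=\sup_{y\in X}\bigl(d(x,y)-f(y)\bigr)\text{ for all }x\in X\Bigr\}
\]
with the supremum metric. It is complete and hyperconvex, the map $x\mapsto d_x$ is an isometric embedding, and $\|f-d_x\|=f(x)$ for all $f\in\E(X)$, see \cite{Isb} and \cite[Section~3]{Lan}.

\begin{proof}[Proof of Theorem~\ref{Thm:Groups}]
Let $X$ be coarsely hyperconvex with constant $c$ and let $f\in\E(X)$. The balls $B(x,f(x))$ are compatible, so there is some $p\in X$ with $d(p,x)\leq f(x)+c$ for all $x$. This means that $\|f-d_p\|=f(p)\leq c$.

Let $\Gamma\subset X$ be a subset as in the definition of bounded geometry. By the above, there are some $c'>0$ and a map $\pi\colon\E(X)\to\Gamma$ which moves every point by at most $c'$. The graph on $\Gamma$ which joins distinct points at distance at most $2c'+1$ has bounded degree. Hence it has a vertex coloring with finitely many colors in which adjacent vertices have different colors. Pull this coloring back by $\pi$. Then $\pi$ is constant on every monochromatic $1$-chain, so we have a $(1,2c')$-coloring of $\E(X)$. Theorem~\ref{Thm:Main} now gives $\asdim X\leq\asdim\E(X)<\infty$.

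If a finitely generated group acts properly and coboundedly on $X$, then any orbit shows that $X$ has bounded geometry. The orbit map is a coarse embedding, and therefore the group has finite asymptotic dimension as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Helly}]
Rounding radii up to integers shows that the vertex set of a Helly graph is coarsely hyperconvex with constant $1$. Hence Theorem~\ref{Thm:Groups} applies to Helly groups. The groups in (i) and (ii) are Helly by the main theorem of Huang and Osajda \cite{HuaO}, and those in (iii) are Helly by \cite{ChaCGHO}.
\end{proof}

For a finite metric space $F$ and $f\in\E(F)$, let $G(f)$ be the graph on $F$ whose edges, possibly loops, are the pairs $\{x,y\}$ with $f(x)+f(y)=d(x,y)$. The number of components of $G(f)$ without a cycle of odd length equals the dimension of the smallest cell of $\E(F)$ containing $f$, see \cite{Dre} or \cite[Section~4]{DesL}.

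\begin{Lem}\label{Lem:Integer}
Let $F$ be a finite metric space with an integer-valued metric and with $\dim\E(F)\leq n$. Then $\E(F)$ has a $\bigl(\frac1{4(n+1)},1\bigr)$-coloring with $n+1$ colors.
\end{Lem}

\begin{proof}
Let $f\in\E(F)$. Along every edge of $G(f)$ we have $f(x)\equiv-f(y)$ modulo $\Z$. Hence the distance from $f(x)$ to $\Z$ is constant on each component of $G(f)$, and it equals $0$ or $\frac12$ if the component contains a cycle of odd length. So this distance takes at most $n$ values in $(0,\frac12)$. Consequently, there is some $i\in\{0,\ldots,n\}$ such that $f$ takes no value in
\[
S_i:=(\Z+I_i)\cup(\Z-I_i),\quad\text{where }I_i:=\Bigl(\frac{i}{2(n+1)},\frac{i+1}{2(n+1)}\Bigr).
\]
Give $f$ such an $i$ as its color. The components of $\R\setminus S_i$ have length less than $1$, and their mutual distances are at least $\frac1{2(n+1)}$. Along a $\frac1{4(n+1)}$-chain of color $i$, the value at any $x\in F$ therefore stays in one of these components. Hence the chain has diameter at most $1$.
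\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Combinatorial}]
Put $N:=n+1$ and $D:=4(n+1)$, and multiply the metric of $X$ by $D$. By Lemma~\ref{Lem:Integer}, for every finite $F\subset X$ the hyperconvex space $\E(F)$ now has a $(1,D)$-coloring with $N$ colors. By Proposition~\ref{Prop:Global}, its subset $F$ has an $(r,r^{2P})$-coloring with $6^NN$ colors for all $r\geq r_0$. Since $r_0$ and $P$ depend only on $n$, Lemma~\ref{Lem:Compactness} gives the same for $X$.
\end{proof}


\end{document}
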